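\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}^{s}_{\infty}}
\newcommand{\cl}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Strong barriers for nondivergence equations]{The critical dimension for strong barriers and Kellogg's theorem in nondivergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For linear elliptic equations in divergence form, the dimension $n-2$ is the threshold for boundary regularity.
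We find its counterpart $d(n,\Lambda)$ for nondivergence and fully nonlinear equations with ellipticity ratio $\Lambda$.
It has two roles:
(i) uniform thickness of the complement in a dimension $s>d$ yields strong barriers and H\"older solvability with singular data, and no $s<d$ does;
(ii) the irregular points of an arbitrary bounded open set have Hausdorff dimension at most $d$, and this value is attained.
We prove that $d=2(\Lambda-1)/(\Lambda+1)$ in the plane,
and that $n-d\sim 2n(n-1)^{n}\Lambda^{1-n}$ as $\Lambda\to\infty$ in every dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Fix $n\ge2$ and $\Lambda>1$, and let $\Omega$ be a proper open subset of $\R^n$.
This paper concerns the boundary behavior of viscosity solutions to
\begin{equation}\label{eqn:problem}
\begin{cases}
F(x,D^2u)=f(x) & \text{in}\ \Omega,\\
u=g & \text{on}\ \partial\Omega .
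\end{cases}
\end{equation}
Here $F$ is continuous, $F(x,0)=0$, and
\begin{equation}\label{eqn:elliptic}
\tr Y\le F(x,X+Y)-F(x,X)\le\Lambda\tr Y
\end{equation}
for $x\in\Omega$ and symmetric matrices $X,Y$ with $Y\ge0$.
The basic example is $Lu=\tr(A(x)D^2u)$ with $I\le A(x)\le\Lambda I$.
Bellman and Isaacs operators are also covered.
Continuity in $x$ is required only inside $\Omega$, and no constant below depends on it.

We ask how large the complement of $\Omega$ must be for solutions to attain their boundary values.
In divergence form, the answer does not depend on the ellipticity \cite{LSW}.
The irregular points have capacity zero by Kellogg's theorem, so their dimension is at most $n-2$.
If the complement is uniformly thick in some dimension $s>n-2$, then Ancona's theorem \cite{Ancona} provides a \emph{strong barrier}.
This is a positive function $w$ with $-Lw\ge cw/\delta^2$, where $\delta$ is the distance to the boundary.
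Hara \cite{Hara} extended the construction to weighted quasilinear operators.
He also made $w$ comparable to a power of $\delta$ and used it to solve Poisson-type equations whose data blow up at the boundary.
These results rest on variational capacity, which is not available for \eqref{eqn:problem}.
The standard substitute in the Krylov--Safonov theory is density of the complement in Lebesgue measure, that is, $s=n$.

We show that for each $n$ and $\Lambda$ a single number $d=d(n,\Lambda)\in(n-2,n)$ takes the place of $n-2$.
Thickness in any dimension $s>d$ gives one strong barrier for all operators satisfying \eqref{eqn:elliptic}.
For each $0<s<d$, on the other hand, there is an Ahlfors $s$-regular set all of whose points are irregular for one linear operator (Theorem \ref{thm:main}).
The positive part yields globally H\"older continuous solutions of \eqref{eqn:problem} with singular $f$ (Theorem \ref{thm:Dirichlet}).
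With no assumption on the bounded set $\Omega$, all boundary points outside a set of dimension at most $d$ are regular for all operators at once, and this bound is attained (Theorem \ref{thm:Kellogg}).
Moreover (Theorem \ref{thm:value}),
\[
d(2,\Lambda)=2\,\frac{\Lambda-1}{\Lambda+1},
\qquad
d(3,\Lambda)=3\,\frac{2\Lambda-1}{2\Lambda+1}\quad\text{if}\ \Lambda\le4,
\]
and, for every fixed $n$,
\[
d(n,\Lambda)=n-\bigl(2n(n-1)^n+o(1)\bigr)\Lambda^{1-n}\quad\text{as}\ \Lambda\to\infty .
\]

The method is to count the small balls on which one bounded subsolution can vanish while being of nearly unit size close by.
If such balls are always few, a growth lemma for Hausdorff content follows.
If they are many at a single scale, the subsolution can be glued to rescaled copies of itself, and it then tends to $-\infty$ on a Cantor set.
Thus the two thresholds coincide, even where we cannot compute them.
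Two questions remain open here: the exact value of $d$ outside the cases displayed above, and the existence of strong barriers when $s=d$.

\subsection*{Organization of the paper}
Definitions and earlier results are collected in \S\ref{sec:setting}.
Two lemmas on maxima of subsolutions are proved in \S\ref{sec:op}.
The number $d$ and the growth lemma appear in \S\ref{sec:reg}.
The barriers and the counterexamples are built in \S\ref{sec:barriers}, and $d$ is computed in \S\ref{sec:value}.
We return to \eqref{eqn:problem} in \S\ref{sec:Dirichlet}.

\subsection*{Notation}
\begin{itemize}
\item $B(x,r):=$ the open ball, $\cl B(x,r):=$ its closure, and $B_r:=B(0,r)$.
\item $\delta_\Gamma:=$ the distance to a closed set $\Gamma$, and $\delta:=\delta_{\partial\Omega}$.
\item $X_\pm:=$ the positive and negative parts of a number or a symmetric matrix.
\item $\dim E:=$ the Hausdorff dimension of $E$.
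\end{itemize}
The constants $c,C>0$ may change from line to line.

\section{Setting and related work}\label{sec:setting}

\subsection{The extremal operator}
Pucci's maximal operator is
\[
\M(X):=\max_{I\le A\le\Lambda I}\tr(AX)=\Lambda\tr X_+-\tr X_- .
\]
By \eqref{eqn:elliptic}, $-\M(-X)\le F(x,X)\le\M(X)$.
We also have
\begin{equation}\label{eqn:monotone}
\M(X+Y)\ge\M(X)+\tr Y\quad\text{if}\ Y\ge0 .
\end{equation}
Hence the cone $\cone:=\{X:\M(X)\ge0\}$ is stable under addition of nonnegative matrices. It is not convex.

Unless another equation is named, a \emph{subsolution} is an upper semicontinuous function with $\M(D^2u)\ge0$ in the viscosity sense.
The maximum of two subsolutions is a subsolution, and so is a $C^{1,1}$ function with $D^2u\in\cone$ a.e.
For a continuous function $u\ge0$, an inequality $\M(D^2u)\ge f$ with $f\le0$ needs to be checked only on $\{u>0\}$.
Throughout,
\[
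\beta:=(n-1)\Lambda-1>0,\qquad \Phi(x):=-|x|^{-\beta}.
\]
Then $\M(D^2\Phi)=0$ in $\R^n\setminus\{0\}$.

We use the following standard facts from \cite{CC,CIL}.
The comparison principle holds for $\M(D^2u)=f$ on bounded open sets when $f$ is continuous.
Solutions of $\M(D^2u)=0$ are $C^2$ (Evans--Krylov), and nonnegative ones satisfy the Harnack inequality.
Solutions of $F(x,D^2u)=f$ satisfy interior H\"older estimates with an exponent $\alpha_{KS}(n,\Lambda)\in(0,1)$ (Krylov--Safonov).
Finally, by \cite{CKLS}, the Dirichlet problem for this equation with continuous data has a viscosity solution in $C(\cl{\Omega'})$ on every smooth open set $\Omega'\Subset\Omega$.

\subsection{Hausdorff content and regular points}
For $s>0$, let $\Hc(E)$ be the infimum of $\sum r_i^s$ over all countable covers of $E$ by balls of radii $r_i$.
For a nonempty closed set $\Gamma\subset\partial\Omega$, our thickness condition is
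\begin{equation}\label{eqn:thick}
\Hc\bigl(\cl B(\xi,R)\setminus\Omega\bigr)\ge\gamma R^s
\quad\text{for all}\ \xi\in\Gamma,\ R>0,
\end{equation}
with some $\gamma>0$.
If $s>n-p$, it implies the unweighted $p$-capacity density condition of \cite{Hara}.
Conversely, a uniformly $p$-fat complement with $1<p\le n$ satisfies it for some $s>n-p$, by a theorem of Lewis \cite{Lewis}.

Let $\Omega$ be bounded.
We call $\xi\in\partial\Omega$ \emph{$\Lambda$-regular} if there is a lower semicontinuous function $w$ on $\Omega$ with
\begin{equation}\label{eqn:regular}
\M(D^2w)\le0,\qquad w(x)\ge|x-\xi|^2,\qquad \lim_{x\to\xi}w(x)=0 .
\end{equation}
In this case $g(\xi)\pm(\epsilon+C_\epsilon w)$ are upper and lower barriers for \eqref{eqn:problem} with $f=0$.
Thus the Perron solutions attain the value $g(\xi)$ for every $F$ and every continuous $g$.

Miller \cite{Miller} showed that the regular points of a nondivergence operator can differ from those of the Laplacian.
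Landis \cite{Landis} proved a growth lemma in terms of the capacity of the kernel $|x|^{-\beta}$.
It covers \eqref{eqn:thick} for $s>\beta$, a range that is empty once $\Lambda\ge(n+1)/(n-1)$.
The growth lemma of Krylov and Safonov \cite{KS} covers $s=n$ for all $\Lambda$.
Wiener-type tests were given by Bauman \cite{Bauman} for linear operators, by Labutin \cite{Labutin} for Hessian operators, and by Lee and Lee \cite{LL} for homogeneous uniformly elliptic operators.
These tests use capacities attached to the operator.
We are not aware of an earlier sharp dimensional bound for the class \eqref{eqn:elliptic}, for any $\Lambda>1$.

Our upper bounds for $d$ come from Hessian estimates of the type introduced by Lin \cite{Lin}.
Armstrong, Silvestre and Smart \cite{ASS} bounded the possible exponent from above, using lattices of radial singularities.
Nascimento and Teixeira \cite{NT} recently proved that the optimal exponent is $2/(\Lambda+1)$ for $n=2$, and $3/(2\Lambda+1)$ for $n=3$ and $\Lambda\le4$.
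We use both ideas in \S\ref{sec:value}.
The lattice example has the critical scaling known from homogenization of perforated domains and obstacles \cite{CM,CL}.
For large $\Lambda$ we also use staircase laminates, which go back to Faraco \cite{Faraco}.
The additional difficulty is that a dimension estimate must pay for every length scale used in the lamination.

\section{Maxima of subsolutions}\label{sec:op}

The first lemma is a form of the Perron--Ishii argument; see \cite[\S4]{CIL}.

\begin{lemma}\label{lem:perron}
Let $f\in C(\Omega)$, and let $\mathcal S$ be a nonempty family of continuous functions with $\M(D^2v)\ge f$ in $\Omega$ which is locally bounded from above.
Assume that $\mathcal S$ is closed under finite maxima.
Assume also that, if $v\in\mathcal S$, then $\mathcal S$ contains every continuous $\tilde v\ge v$ with $\M(D^2\tilde v)\ge f$ that equals $v$ outside a compact subset of $\Omega$.
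Then $w=\sup_{v\in\mathcal S}v$ is lower semicontinuous and $\M(D^2w)\le f$.
\end{lemma}

\begin{proof}
Semicontinuity is clear.
Suppose that $\varphi\in C^2$ touches $w$ from below at $x_0$ and that $\M(D^2\varphi(x_0))>f(x_0)$.
For small $\epsilon$ and $r$, the function $\psi=\varphi+\epsilon(r^2/2-|x-x_0|^2)$ satisfies $\M(D^2\psi)\ge f$ in $B=B(x_0,r)$ and $\psi<w$ on $\partial B$.
By compactness, some $v\in\mathcal S$ exceeds $\psi$ on $\partial B$.
Replacing $v$ by $\max\{v,\psi\}$ in $B$ gives a member of $\mathcal S$ that exceeds $w$ at $x_0$, a contradiction.
\end{proof}

Since $\cone$ is not convex, a maximum cannot simply be mollified. We use the following substitute.

\begin{lemma}\label{lem:glue}
Let $u_1,u_2$ be $C^2$ subsolutions near the closure of a bounded open set $G$.
Assume that $v=u_1-u_2$ has no zero on $\partial G$, and that $\nabla v\ne0$ at its zeros in $G$.
Then there is a $C^2$ subsolution in $G$ which equals $\max\{u_1,u_2\}$ near $\partial G$.
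\end{lemma}

\begin{proof}
Let $\chi''(t)=\frac34(1-t^2)_+$ and $\chi=0$ on $(-\infty,-1]$.
Then $\chi(t)=t$ for $t\ge1$, and $\min\{\chi',1-\chi'\}\le\chi''$.
The Hessian of $u=u_2+\epsilon\chi(v/\epsilon)$ is
\[
\chi'D^2u_1+(1-\chi')D^2u_2+\epsilon^{-1}\chi''\,\nabla v\otimes\nabla v .
\]
By \eqref{eqn:monotone} and the Lipschitz continuity of $\M$,
\[
\M(D^2u)\ge-C\min\{\chi',1-\chi'\}+\epsilon^{-1}\chi''|\nabla v|^2 .
\]
For all small $\epsilon$ we have $|\nabla v|\ge c>0$ on $\{|v|\le\epsilon\}$, so the right-hand side is nonnegative.
\end{proof}

\section{Regularity estimates}\label{sec:reg}

Let $0<r\le1/10$ and $0<b\le1$.
A finite set $Z\subset\cl B_1$ is an \emph{$(r,b)$-configuration} if its points are at mutual distance at least $10r$, and there is a subsolution $h\colon B_4\to[0,1]$ with
\begin{equation}\label{eqn:configuration}
h=0\ \text{on}\ \cl B(z,r),\qquad \max_{\cl B(z,2r)}h\ge b
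\qquad\text{for all}\ z\in Z .
\end{equation}
Let $N(r,b)$ be the largest cardinality of such a set, or $1$ if there is no nonempty one.
We define
\begin{equation}\label{eqn:def_d}
d=d(n,\Lambda):=\lim_{\eta\downarrow0}\ \limsup_{r\to0}\frac{\log N(r,r^\eta)}{\log(1/r)} .
\end{equation}
The inner upper limit is nondecreasing in $\eta$, so the outer limit exists and is an infimum.

\begin{proposition}\label{prop:growth}
Let $d<s\le n$.
There are $c,\kappa>0$, depending only on $n$, $\Lambda$ and $s$, such that every subsolution $u\colon B_4\to[0,1]$ satisfies
\[
\max_{\cl B_1}u\le1-c\,\Hc\bigl(\cl B_1\cap\{u=0\}\bigr)^\kappa .
\]
\end{proposition}

\begin{proof}
Let $E=\cl B_1\cap\{u=0\}$. We may assume that $\gamma:=\Hc(E)>0$. Note that $\gamma\le1$.
Put $r_j=2^{-j}$.
By \eqref{eqn:def_d}, we can fix $\eta>0$ and $j_0\ge4$ such that
\[
N(r_j,r_j^\eta)\le r_j^{-s+2\eta}\quad\text{for}\ j\ge j_0,
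\qquad
\sum_{j\ge j_0}2r_j^\eta\le\frac12 .
\]
Set
\[
M_j(x)=\max_{\cl B(x,r_j)}u,
\qquad
E_j=\{x\in\cl B_1: M_{j-1}(x)-M_j(x)\ge2r_j^\eta\}.
\]

For $x\in E_j$, let $t(x)$ be the least integer multiple of $r_j^\eta$ which is not smaller than $M_j(x)$.
Then $M_j(x)\le t(x)\le M_{j-1}(x)-r_j^\eta$, and $t(x)$ takes at most $2r_j^{-\eta}$ values.
For each value $t$, choose a maximal $10r_j$-separated subset of $\{x\in E_j:t(x)=t\}$.
The function $h=(u-t)_+$ shows that it is an $(r_j,r_j^\eta)$-configuration.
Therefore, for $j\ge j_0$,
\[
\Hc(E_j)\le2r_j^{-\eta}\,r_j^{-s+2\eta}\,(10r_j)^s=Cr_j^\eta .
\]

Let $k\ge j_0$ be the least integer with $\sum_{j\ge k}Cr_j^\eta<\gamma$.
Then $r_k\ge c\gamma^{1/\eta}$, and there is a point $x\in E\setminus\bigcup_{j\ge k}E_j$.
Upper semicontinuity gives $M_j(x)\to0$.
Summing the increments, we obtain $u\le1/2$ on $\cl B(x,r_k)$.
Comparison with a radial solution now yields
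\[
u(y)\le1-\frac12\,\frac{|y-x|^{-\beta}-3^{-\beta}}{r_k^{-\beta}-3^{-\beta}}
\quad\text{for}\ r_k<|y-x|<3 .
\]
Since $|y-x|\le2$ for $y\in\cl B_1$, the assertion follows with $\kappa=\beta/\eta$.
\end{proof}

\begin{lemma}\label{lem:decay}
Assume \eqref{eqn:thick} with $d<s\le n$.
There is $\alpha_0=\alpha_0(n,\Lambda,s,\gamma)\in(0,\alpha_{KS}]$ with the following property.
Let $\xi\in\Gamma$, $R>0$ and $k\in\mathbb N$.
Let $v\ge0$ be continuous on $\cl B(\xi,4^kR)$ and zero outside $\Omega$.
If $\M(D^2v)\ge-f_0$ in $B(\xi,4^kR)$ for a constant $f_0\ge0$, then
\[
\max_{\cl B(\xi,R)}v\le4^{-k\alpha_0}\max_{\cl B(\xi,4^kR)}v+16^kf_0R^2 .
\]
\end{lemma}

\begin{proof}
Choose $\alpha_0$ with $1-c\gamma^\kappa\le4^{-\alpha_0}$.
By \eqref{eqn:monotone}, the function
\[
\Bigl(v+\frac{f_0}{2n}\bigl(|x-\xi|^2-R^2\bigr)\Bigr)_+
\]
is a subsolution, and it vanishes on $\cl B(\xi,R)\setminus\Omega$.
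After scaling, Proposition \ref{prop:growth} gives
\[
\max_{\cl B(\xi,R)}v\le4^{-\alpha_0}\max_{\cl B(\xi,4R)}v+4f_0R^2 .
\]
Apply this inequality with the radii $R,4R,\dots,4^{k-1}R$.
\end{proof}

\section{Construction of strong barriers}\label{sec:barriers}

\begin{theorem}\label{thm:main}
Let $d=d(n,\Lambda)$ be given by \eqref{eqn:def_d}.
\begin{enumerate}
\item[(i)]
Assume \eqref{eqn:thick} with $d<s\le n$, and let $0<\alpha<\alpha_0$.
Then there is a lower semicontinuous function $w$ on $\Omega$ such that
\begin{equation}\label{eqn:barrier}
-\M(D^2w)\ge\delta_\Gamma^{\alpha-2},
\qquad
\frac{1}{20n}\,\delta_\Gamma^\alpha\le w\le C\delta_\Gamma^\alpha,
\end{equation}
where $C=C(n,\Lambda,s,\gamma,\alpha)$.
In particular, $-F(x,D^2w)\ge C^{-1}w/\delta_\Gamma^2$ for every $F$ as in \eqref{eqn:elliptic}.
\item[(ii)]
Let $0<s<d$.
There are a self-similar Ahlfors $s$-regular compact set $E\subset B_2$, coefficients $A\in C^\infty(\R^n\setminus E)$ with $I\le A\le\Lambda I$, and $V\in C^2(\R^n\setminus E)$ such that
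\begin{equation}\label{eqn:polar}
LV:=\tr(AD^2V)>0,\qquad V(x)\to-\infty\ \ \text{as}\ \delta_E(x)\to0 .
\end{equation}
The domain $\Omega=B_4\setminus E$ satisfies \eqref{eqn:thick} with $\Gamma=\partial\Omega$.
However, every positive $L$-supersolution in $\Omega$ is bounded away from zero near $E$.
\end{enumerate}
\end{theorem}

The next lemma turns one configuration into a Cantor set.

\begin{lemma}\label{lem:cantor}
There is $c=c(n,\Lambda)\in(0,1/4]$ with the following property.
Let $Z$ be an $(r,b)$-configuration with at least two points, and let $0<\rho\le cb^{1/\beta}r$.
Let $E$ be the attractor of the maps $S_z(x)=z+\rho x$, $z\in Z$.
Then there is a subsolution $U\in C^2(\R^n\setminus E)$ such that $U(x)\to-\infty$ as $\delta_E(x)\to0$.
\end{lemma}

\begin{proof}
Let $D=B_3\setminus\bigcup_{z\in Z}\cl B(z,r)$.
Let $H\in C^2(D)\cap C(\cl D)$ solve $\M(D^2H)=0$, with $H=1$ on $\partial B_3$ and $H=0$ on the small spheres.
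By comparison, $h\le H\le1$, where $h$ is as in \eqref{eqn:configuration}.
The maximum principle in $B(z,4r)\setminus\cl B(z,r)$ shows that $H\ge b$ at some point of $\partial B(z,4r)$.
This sphere is connected and has distance at least $3r$ from $\partial D$.
Hence the Harnack inequality gives
\[
H\ge b_0:=c_0b\quad\text{on}\ \partial B(z,4r),\qquad c_0=c_0(n,\Lambda)\in(0,1].
\]

We first attach radial solutions to $H$ along each component of $\partial D$.
Let $R_\infty=C_0\Phi+C_1$, with constants chosen so that $R_\infty=-1$ on $\partial B_2$ and $R_\infty=2$ on $\partial B_3$.
Then $C_0>0$ and $C_1>2$. Put
\[
c_*=C_1-\frac{b_0}2>0,
\qquad
R_z(x)=R_\infty(S_z^{-1}x)-c_*=\frac{b_0}{2}-C_0\Bigl(\frac{\rho}{|x-z|}\Bigr)^{\beta}.
\]
If $c$ is small, then $b_0/4\le R_z\le b_0/2$ for $|x-z|\ge r$.
Thus, for small $\tau>0$,
\begin{equation}\label{eqn:order}
\begin{aligned}
&H<R_z\ \text{on}\ \partial B(z,r+\tau), &\qquad &H>R_z\ \text{on}\ \partial B(z,4r),\\
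&H>R_\infty\ \text{on}\ \partial B_2, &\qquad &H<R_\infty\ \text{on}\ \partial B_{3-\tau}.
\end{aligned}
\end{equation}

Mollifications of $H$ converge to $H$ in $C^2_{\mathrm{loc}}(D)$.
Adding a small multiple of $|x|^2$ to one of them, we obtain a smooth subsolution $\tilde H$ near $\cl B_{3-\tau}\setminus\bigcup_zB(z,r+\tau)$ which still satisfies \eqref{eqn:order}.
By Sard's theorem, after adding a small constant we may assume that $0$ is a regular value of $\tilde H-R_\infty$ and of every $\tilde H-R_z$.
Apply Lemma \ref{lem:glue} in the disjoint annuli bounded by the spheres in \eqref{eqn:order}.
Keep $\tilde H$ on $\cl B_2\setminus\bigcup_zB(z,4r)$, and use the radial functions in the remaining regions.
This gives a subsolution $\Psi\in C^2(\R^n\setminus Z)$, bounded from above, with
\begin{equation}\label{eqn:ends}
\Psi=R_\infty\ \ \text{for}\ |x|\ge3,
\qquad
\Psi=R_\infty\circ S_z^{-1}-c_*\ \ \text{for}\ 0<|x-z|\le r .
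\end{equation}

We now iterate.
The balls $S_z(\cl B_4)\subset\cl B(z,r)$ are disjoint and lie in $B_2$.
Let $G=B_4\setminus\bigcup_zS_z(\cl B_3)$.
Set $U=\Psi$ on $G\cup(\R^n\setminus B_4)$.
For each composition $S$ of $k\ge1$ of the maps $S_z$, set
\[
U=\Psi\circ S^{-1}-kc_*\quad\text{on}\ S(G).
\]
These open sets cover $\R^n\setminus E$.
They overlap only in the annuli $S(B_4\setminus\cl B_3)$, where the two definitions agree by \eqref{eqn:ends}.
Hence $U$ is a $C^2$ subsolution.
Since $U\le\sup\Psi-kc_*$ on $S(B_4)\setminus E$, it tends to $-\infty$ at $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Let $\mathcal S$ be the family of nonnegative $v\in C(\cl\Omega)$, with compact support disjoint from $\Gamma$, such that
\[
\M(D^2v)\ge-\delta_\Gamma^{\alpha-2}\ \ \text{in}\ \Omega,
\qquad
v\le\delta_\Gamma^\alpha\ \ \text{on}\ \partial\Omega .
\]
Let $v\in\mathcal S$. The number $M=\sup_\Omega v/\delta_\Gamma^\alpha$ is finite, and we bound it independently of $v$.
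Choose $k$ and $\tau$ with $4^{k(\alpha-\alpha_0)}\le1/4$ and $\tau^\alpha=1/4$.
Given $x\in\Omega$, put $R=\delta_\Gamma(x)$ and take $\xi\in\Gamma$ with $|x-\xi|=R$.
The function
\[
\tilde v=\bigl(v-M(\tau R)^\alpha-(4^kR)^\alpha\bigr)_+
\]
vanishes on $\partial\Omega\cap\cl B(\xi,4^kR)$ and on $\{\delta_\Gamma\le\tau R\}$.
Its extension by zero therefore satisfies the assumptions of Lemma \ref{lem:decay} with $f_0=(\tau R)^{\alpha-2}$.
We get
\[
\frac{v(x)}{R^\alpha}\le M\tau^\alpha+4^{k\alpha}+4^{k(\alpha-\alpha_0)}M+16^k\tau^{\alpha-2}\le\frac M2+C .
\]
Hence $M\le2C$.

By Lemma \ref{lem:perron}, $w=\sup_{v\in\mathcal S}v$ satisfies the differential inequality and the upper bound in \eqref{eqn:barrier}.
With $x$ and $R$ as above, we have $R/2\le\delta_\Gamma\le3R/2$ on $\cl B(x,R/2)$.
Therefore the restriction to $\cl\Omega$ of
\[
y\mapsto\frac{R^{\alpha-2}}{5n}\Bigl(\frac{R^2}4-|y-x|^2\Bigr)_+
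\]
belongs to $\mathcal S$. This gives the lower bound.

(ii) Choose $\eta>0$ with $(d-\eta)/s>1+\eta/\beta$.
By \eqref{eqn:def_d}, there are $(r,r^\eta)$-configurations with $N\ge r^{-d+\eta}$ points and with $r$ arbitrarily small.
For small $r$, Lemma \ref{lem:cantor} applies with $\rho=N^{-1/s}$.
The pieces $S_z(E)$ are disjoint and $N\rho^s=1$, so $E$ is Ahlfors $s$-regular \cite{Hutchinson}.
This fact and the exterior of $B_4$ give \eqref{eqn:thick}.
The set $\Omega$ is connected, because it is the union of the overlapping connected sets $G$ and $S(G)$.

Let $V=U+|x|^2$, so that $\M(D^2V)>0$.
Near each point of $\R^n\setminus E$, some constant matrix $I\le A\le\Lambda I$ satisfies $\tr(AD^2V)>0$.
A partition of unity gives smooth coefficients with \eqref{eqn:polar}.

Finally, let $w>0$ be an $L$-supersolution in $\Omega$.
Since $LV>0$, the function $w-\epsilon V$ has no interior minimum for $\epsilon>0$, and it tends to $+\infty$ at $E$.
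Letting $\epsilon\to0$, we obtain
\begin{equation}\label{eqn:minimum}
w\ge\min_{\partial B_3}w>0\quad\text{in}\ B_3\setminus E .
\end{equation}
This completes the proof.
\end{proof}

\section{Computation of the critical dimension}\label{sec:value}

\begin{theorem}\label{thm:value}
For all $n\ge2$ and $\Lambda>1$,
\begin{equation}\label{eqn:bounds}
n-2<n\,\frac{(n-1)\Lambda-1}{(n-1)\Lambda+1}\le d(n,\Lambda)<n .
\end{equation}
The middle inequality is an equality if $n=2$, or if $n=3$ and $\Lambda\le4$.
For every $n\ge2$,
\begin{equation}\label{eqn:asymptotics}
\lim_{\Lambda\to\infty}\Lambda^{n-1}\bigl(n-d(n,\Lambda)\bigr)=2n(n-1)^n .
\end{equation}
\end{theorem}

\subsection{Upper bounds}
For $0<\epsilon<1$ and a symmetric matrix $Y\le I$, define
\[
J_\epsilon(Y)=\int_0^\infty t^{\epsilon-1}\Bigl(1-\mathbf 1_{\{t\ge1\}}\det\Bigl(I-\frac Yt\Bigr)\Bigr)dt
=\frac1\epsilon+\int_0^1\frac{1-\det(I-\tau Y)}{\tau^{1+\epsilon}}\,d\tau .
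\]
For $1\le m\le n-1$, let $Y_m$ be the diagonal matrix with $n-m$ entries equal to $1$ and $m$ entries equal to $-(n-m)\Lambda/m$.

The Hessian estimate \eqref{eqn:hessian} below follows the method of Nascimento and Teixeira \cite{NT}, in which the area formula is integrated over all openings of the touching paraboloids.
We include its proof because we need it in every dimension.

\begin{lemma}\label{lem:upper}
If $J_\epsilon(Y_m)>0$ for $1\le m\le n-1$, then $N(r,b)\le Cb^{-\epsilon}r^{2\epsilon-n}$.
In particular, $d\le n-2\epsilon$.
\end{lemma}

\begin{proof}
We first show that $J_\epsilon\ge c>0$ on the compact set $\{Y\in\cone:Y\le I\}$.
By continuity, pointwise positivity suffices.
If $Y\ge0$, then $J_\epsilon(Y)\ge1/\epsilon$.
Otherwise $Y$ has $m\in\{1,\dots,n-1\}$ negative eigenvalues.
The other eigenvalues have a mean $\lambda\in(0,1]$, and the negative ones have a mean at least $-\lambda(n-m)\Lambda/m$.
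The arithmetic-geometric mean inequality, applied to the two groups, gives $\det(I-\tau Y)\le\det(I-\tau\lambda Y_m)$ for $0\le\tau\le1$.
A change of variables then yields
\[
J_\epsilon(Y)\ge J_\epsilon(\lambda Y_m)
=\lambda^\epsilon J_\epsilon(Y_m)+\int_\lambda^1t^{\epsilon-1}\det\Bigl(I-\frac{\lambda Y_m}t\Bigr)dt>0 .
\]

Let $Z$ and $h$ be as in \eqref{eqn:configuration}.
Extend $v=(h+4-|x|^2)_+$ by zero to $\R^n$.
Then $0\le v\le5$, $v=0$ outside $B_{\sqrt5}$, and $\M(D^2v+2I)\ge0$ in $\R^n$.
For small $\sigma>0$, the sup-convolution
\[
w(x)=\max_y\Bigl(v(y)-\frac{|x-y|^2}{2\sigma}\Bigr)
\]
is nonnegative, semiconvex, and zero outside $B_3$.
It satisfies the same differential inequality.
Thus $X:=D^2w+2I$ belongs to $\cone$ and satisfies $X\ge-\sigma^{-1}I$ a.e.

Let $\Theta(x)$ be the least $t\ge3$ such that a paraboloid with Hessian $(t-2)I$ lies above $w$ on $\R^n$ and touches it at $x$.
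By Alexandrov's theorem, $\Theta<\infty$ and $X\le\Theta I$ a.e.
Fix $t\ge3$.
By semiconvexity, $\nabla w$ exists and is Lipschitz on the closed set $\{\Theta\le t\}$.
For $y\in B_3$, let $x$ maximize $w(x)-(t-2)|x-y|^2/2$.
Then $x=y$ or $w(x)>0$, so $x\in B_3$.
Moreover, $\Theta(x)\le t$ and $y=x-\nabla w(x)/(t-2)$.
The area formula gives
\[
|B_3|\le\Bigl(\frac t{t-2}\Bigr)^n\int_{B_3\cap\{\Theta\le t\}}\det\Bigl(I-\frac Xt\Bigr)dx,
\]
and hence
\[
\int_{B_3}\Bigl(1-\mathbf 1_{\{\Theta\le t\}}\det\Bigl(I-\frac Xt\Bigr)\Bigr)dx\le\frac{2n|B_3|}t .
\]
Multiply by $t^{\epsilon-1}$ and integrate over $(3,\infty)$.
The integrand is at least $-C_\sigma t^{\epsilon-2}$, so the integrals may be interchanged.
The integral in $t$ equals $\Theta^\epsilon J_\epsilon(X/\Theta)-3^\epsilon/\epsilon$.
Consequently,
\begin{equation}\label{eqn:hessian}
\int_{B_3}\Theta^\epsilon\,dx\le C(n,\Lambda,\epsilon).
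\end{equation}

Let $z\in Z$ and $P(x)=4-|x|^2/(1+2\sigma)$.
If $\sigma$ is small in terms of $r$ and $b$, then \eqref{eqn:configuration} gives $w=P$ on $B(z,r/2)$, and $w(y)\ge P(y)+b/2$ at some $y\in\cl B(z,2r)$.
A paraboloid touching $w$ at $x\in B(z,r/2)$ is tangent to $P$, and $D^2P\ge-2I$.
Therefore $b/2\le\Theta(x)|x-y|^2/2$, and $\Theta\ge b/(3r)^2$ on $B(z,r/2)$.
These balls are disjoint, so \eqref{eqn:hessian} proves the lemma.
\end{proof}

\subsection{Lower bounds}
Let $Q=(0,1)^n$.
A \emph{$(K,\ell,\mu)$-block} is a function $\phi\in C^{1,1}(\R^n)$, supported in $\cl Q$, with two properties:
$I+D^2\phi\in\cone$ a.e., and $I+D^2\phi\ge KI$ a.e.\ on a family of dyadic subcubes of side $\ell$ and total measure at least $\mu$.

For $0<a\le(n-1)\Lambda$ and $1<K\le\infty$, put
\[
\psi_{a,K}(x)=-\int_{\min\{|x|,1\}}^1\bigl(\min\{K,t^{-1-a}\}-1\bigr)\,t\,dt\le0 .
\]
The matrix $I+D^2\psi_{a,K}$ equals $I$ for $|x|>1$ and $KI$ for $|x|<K^{-1/(1+a)}$.
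Between these radii,
\begin{equation}\label{eqn:radial}
I+D^2\psi_{a,K}=|x|^{-1-a}\Bigl(I-(1+a)\frac{x\otimes x}{|x|^2}\Bigr)\in\cone .
\end{equation}

\begin{lemma}\label{lem:lower}
We have $d\ge n\beta/(\beta+2)$.
If there is an $(\ell^{-2},\ell,\mu)$-block with $\ell<1$ and $\mu>0$, then
\[
d\ge n-\frac{\log\mu}{\log\ell}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ be any $(K,\ell,\mu)$-block, and let $M\ge\max\{1,\|\phi\|_\infty,K\ell^2\}$.
Let $Z$ be the set of centers of its cubes, and put
\[
U(x)=\frac{|x|^2}2+\phi(x)+\frac{K\ell^2}4\sum_{z\in Z}\psi_{\beta+1,\infty}\Bigl(\frac{2(x-z)}\ell\Bigr).
\]
By \eqref{eqn:monotone} and \eqref{eqn:radial}, $U$ is a subsolution outside $Z$.
With constants depending only on $n$ and $\Lambda$, we have $U\le C_1M$ in $B_{4\sqrt n}$ and
\[
\bigl|U(x)+c_1K\ell^2(\ell/|x-z|)^\beta\bigr|\le C_1M\quad\text{for}\ 0<|x-z|<\ell/2 .
\]
Define $r$ by $c_1K\ell^2(\ell/r)^\beta=C_2M$.
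Here $C_2$ is so large that $10r\le\ell$ and $(1-2^{-\beta})C_2\ge2C_1+1$.
Then
\[
h=\frac{\bigl(U+(C_2-C_1)M\bigr)_+}{C_2M}
\]
is a subsolution in $B_{4\sqrt n}$ with values in $[0,1]$.
It vanishes on each $\cl B(z,r)$ and is at least $1/C_2$ on each $\partial B(z,2r)$.
After a dilation by $n^{-1/2}$, we obtain
\begin{equation}\label{eqn:count}
N\bigl(c\ell(K\ell^2/M)^{1/\beta},\,1/C_2\bigr)\ge\mu\ell^{-n}.
\end{equation}

The zero function is a $(1,\ell,1)$-block for every dyadic $\ell$.
Taking $M=1$ and $\ell\to0$ in \eqref{eqn:count} proves the first assertion.

For the second, start from the given block.
Add the function $\phi((x-x_0)/\ell)$ on each of its cubes $x_0+\ell Q$, and repeat on the resulting smaller cubes.
By \eqref{eqn:monotone}, $k$ generations produce an $(\ell^{-2k},\ell^k,\mu^k)$-block bounded by $k\|\phi\|_\infty$.
With $M=Ck$, \eqref{eqn:count} reads $N(c\ell^kk^{-1/\beta},1/C_2)\ge(\mu\ell^{-n})^k$.
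Let $k\to\infty$.
\end{proof}

We need the usual lamination step, with a bound for the scales that it uses.

\begin{lemma}\label{lem:split}
Let $X=\theta X_1+(1-\theta)X_0$ be symmetric, where $0<\theta<1$ and $X_1-X_0=t\,e\otimes e$ with $t>0$ and $|e|=1$.
For $0<\zeta<1/10$, there is $\phi\in C^{1,1}(\R^n)$, supported in $\cl Q$, such that
\[
X+D^2\phi\ge X_0-C\zeta tI\quad\text{a.e.}
\]
Moreover, $X+D^2\phi$ equals $X_1$ and $X_0$, respectively, on two families of dyadic cubes of side at least $\zeta^3/2$.
Their measures lie in $[\theta-C\zeta,\theta]$ and $[1-\theta-C\zeta,1-\theta]$.
Here $C=C(n)$.
\end{lemma}

\begin{proof}
Let $\varphi$ be $1$-periodic, with $|\varphi|,|\varphi'|\le1$, $\varphi''=1-\theta$ on $(0,\theta)$ and $\varphi''=-\theta$ on $(\theta,1)$.
Take $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$, with $\chi=1$ at distance at least $\zeta$ from $\partial Q$, and with $|D^j\chi|\le C\zeta^{-j}$ for $j=1,2$.
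For $\phi=t\zeta^4\chi\,\varphi(x\cdot e/\zeta^2)$,
\[
|D^2\phi-t\chi\varphi''e\otimes e|\le C\zeta t .
\]
This gives the first assertion.
Along a coordinate direction with $|e_i|\ge n^{-1/2}$, the pattern has period at most $\sqrt n\,\zeta^2$.
Hence the two phases have measures $\theta+O(\zeta^2)$ and $1-\theta+O(\zeta^2)$.
Among the dyadic cubes with side in $(\zeta^3/2,\zeta^3]$, those which meet $\{\chi\ne1\}$ or an interface have total measure at most $C\zeta$.
Discard them, and discard further cubes if this is needed for the upper bounds.
\end{proof}

Raising the Hessian by lamination alone would use too many scales.
We raise it with the radial function instead, and use laminates only to recover most of the thin annulus in \eqref{eqn:radial}.

\begin{lemma}\label{lem:block}
Let $n\ge3$ and $0<\eta<1$.
For all large $\Lambda$, with $\ell=2^{-\lfloor\sqrt\Lambda\rfloor}$ and $K=\ell^{-2}$, there is a $(K,\ell,\mu)$-block such that
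\[
1-\mu\le(1+\eta)^{3n}\,n(n-1)^n\Lambda^{1-n}\log K .
\]
\end{lemma}

\begin{proof}
Let $\lambda=\lambda(n,\eta)\in(1,1+\eta)$ be close to $1$, as specified below, and put
\[
a=\frac{\Lambda}{(n-1)\lambda^2},\qquad \zeta=\Lambda^{-n-1}.
\]
In this proof, the constants do not depend on $\Lambda$.
We start from $u=|x|^2/2$ and add functions supported in dyadic cubes, always keeping $D^2u\in\cone$.
A cube may carry a \emph{label} $X$, which means that $D^2u\ge X$ a.e.\ on it.
By \eqref{eqn:monotone}, each operation needs to be checked only for the label.

\emph{Step 1: repair.}
Consider a cube labelled $t\diag(1,\dots,1,-a)$ in some orthonormal basis, with $t\ge1/\lambda$.
We proceed in rounds.
At the start of a round, every diagonal entry equals $t'$ or $-at'$ for some $t'>0$, and the number $m$ of negative entries satisfies $1\le m\le n-2$.
Using Lemma \ref{lem:split}, split the entries one after another into the two values $\lambda t'$ and $-a\lambda t'$.
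The weights with which a positive entry becomes negative, and a negative entry becomes positive, are respectively
\[
p=\frac{\lambda-1}{\lambda(1+a)}\qquad\text{and}\qquad q=ap .
\]
Abandon a cube as soon as $n-1-m$ positive entries have become negative in the current round.
If all entries are positive at the end of a round, the label is at least $\lambda tI\ge I$.
In that case we relabel the cube by $I$ and stop.

Before each split, at least two entries are positive.
Hence the lower matrix $X_0$ in the split satisfies
\[
\M(X_0)\ge t'\bigl(\Lambda-(n-1)a\lambda\bigr)=t'\Lambda(1-1/\lambda).
\]
The error in Lemma \ref{lem:split} lowers $\M$ by at most $C\Lambda^2\zeta t'$.
So the Hessian stays in $\cone$ for large $\Lambda$.

To estimate the abandoned measure, regard the weights as probabilities.
In one round, let $i$ positive entries and $j$ negative entries change sign.
These are independent binomial variables with parameters $(n-m,p)$ and $(m,q)$.
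The new state is $m'=n-1$ (abandonment) if $m+i\ge n-1$, and $m'=m+i-j$ otherwise.
Define
\[
G(0)=0,\qquad G(n-1)=1,\qquad
G(m)=\frac{(1+\eta)(n-m)}{ma}\,G(m+1)\quad(1\le m\le n-2).
\]
For large $a$, the function $G$ is increasing.
Separating the cases $i=j=0$; $i=0<j$; $i=1$; and $i\ge2$, we find
\[
\frac{\mathbb E\,G(m')}{G(m)}\le(1-q)^m+\frac{C(n)}a+\frac{mq}{1+\eta}+C(n)q^2 .
\]
As $\Lambda\to\infty$, we have $q\to1-1/\lambda$.
Fix $\lambda$ so close to $1$ that the right-hand side is at most $1$ for all large $\Lambda$.
Then $G$ is a supermartingale along the process, and the probability of abandonment is at most
\[
G(1)=(1+\eta)^{n-2}(n-1)a^{2-n}.
\]
Each round ends in the state $0$ with probability at least $q^n/2\ge c$.
After $C\log\Lambda$ rounds, the probability of not having stopped is therefore at most $\zeta$, and we discard the unfinished cubes.

By Lemma \ref{lem:split}, the relative measure of each history is at most its probability, and each level of splitting discards a fraction at most $C\zeta$.
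Thus all of the original cube, except for a fraction at most
\[
\varpi:=G(1)+C\zeta\log\Lambda=(1+o(1))G(1),
\]
is filled with cubes labelled $I$.
Their relative sides are at least $\exp(-C\log^2\Lambda)$.

\emph{Step 2: one cycle.}
Take a cube labelled $I$, and let $v_n$ be the relative measure of its inscribed ball.
Put $a'=a/\lambda^2$, and add the quadratically rescaled copy of $\psi_{a',K}$ on this ball.
Then $D^2u\ge KI$ on a concentric ball which occupies the fraction $\sigma=K^{-n/(1+a')}$ of it, and
\[
1-\sigma\le\frac{n\log K}{a'}=o(1).
\]
Subdivide the cube into dyadic cubes of relative side in $(\zeta/2,\zeta]$, and discard those which meet one of the two spheres.
Label the inner cubes by $KI$ and the outer cubes by $I$.

At the center of a cube in the annulus, the matrix \eqref{eqn:radial} has the form $t_0\diag(1,\dots,1,-a')$ with $t_0\ge1$.
Its oscillation on that cube is at most $C\Lambda^2\zeta t_0=o(t_0)$.
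Hence the cube may be labelled $(t_0/\lambda)\diag(1,\dots,1,-a)$, and we apply Step 1 to it.

After this cycle, a fraction at least $v_n\sigma-C\zeta$ of the original cube is labelled $KI$.
A fraction at most $v_n(1-\sigma)\varpi+C\zeta$ is lost, and the rest is labelled $I$.

\emph{Step 3: iteration.}
Start from $Q$ and repeat the cycle on all cubes labelled $I$.
After $C\log\Lambda$ cycles, these cubes have total measure at most $\zeta$.
Summing a geometric series, we see that the measure $\mu$ of the cubes labelled $KI$ satisfies
\[
1-\mu\le\zeta+\frac{v_n(1-\sigma)\varpi+C\zeta}{v_n\sigma-C\zeta}
\le(1+o(1))\,\lambda^{2n}(1+\eta)^{n-2}\,n(n-1)^n\Lambda^{1-n}\log K .
\]
All their sides are at least $\exp(-C\log^3\Lambda)$, which exceeds $\ell$ for large $\Lambda$.
We may therefore subdivide them into cubes of side $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:value}]
The lower bounds in \eqref{eqn:bounds} follow from Lemma \ref{lem:lower} and $\beta>n-2$.

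Put $P_m(\tau)=\det(I-\tau Y_m)$.
Since $P_1(1)=0$, integration by parts gives
\[
J_\epsilon(Y_1)=\frac{n-1}\epsilon\int_0^1\tau^{-\epsilon}(1-\tau)^{n-2}\bigl(n\Lambda\tau-\Lambda+1\bigr)\,d\tau .
\]
The mean of $\tau$ with respect to $\tau^{-\epsilon}(1-\tau)^{n-2}\,d\tau$ is $(1-\epsilon)/(n-\epsilon)$.
Hence $J_\epsilon(Y_1)>0$ if and only if $\epsilon<n/(\beta+2)$.
If $n=3$ and $\Lambda\le4$, then $2\Lambda+\Lambda^2/4\le3\Lambda$, and so
\[
J_\epsilon(Y_2)-J_\epsilon(Y_1)
=\int_0^1\tau^{-\epsilon}(1-\tau)\Bigl(\Lambda-1-\Bigl(2\Lambda+\frac{\Lambda^2}4\Bigr)\tau\Bigr)d\tau
\ge-\frac\epsilon2J_\epsilon(Y_1).
\]
In this case, and also for $n=2$, Lemma \ref{lem:upper} applies to every $\epsilon<n/(\beta+2)$.
It gives $d\le n\beta/(\beta+2)$, which is the asserted equality.

For general $n$, expansion of the products shows that, for all $m$ and $0\le\tau\le1$,
\[
P_m(\tau)-1\le C(n)\Lambda^{n-2}\tau+(1-\tau)\Bigl(\frac{\Lambda\tau}{n-1}\Bigr)^{n-1}.
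\]
Therefore, for $\epsilon\le1/2$,
\[
J_\epsilon(Y_m)\ge\frac1\epsilon-\frac{(\Lambda/(n-1))^{n-1}}{(n-1-\epsilon)(n-\epsilon)}-C(n)\Lambda^{n-2}.
\]
The right-hand side is positive for small $\epsilon$, so $d<n$.
For fixed $\eta\in(0,1)$ and large $\Lambda$, it is positive when $\epsilon=(1-\eta)n(n-1)^n\Lambda^{1-n}$.
Thus the lower limit in \eqref{eqn:asymptotics} is at least $2n(n-1)^n$.

For $n\ge3$, Lemmas \ref{lem:lower} and \ref{lem:block} give
\[
n-d\le\frac{2\log(1/\mu)}{\log K}\le(1+o(1))(1+\eta)^{3n}\,2n(n-1)^n\Lambda^{1-n}.
\]
Since $\eta$ is arbitrary, \eqref{eqn:asymptotics} follows.
For $n=2$, it follows from the exact formula.
\end{proof}

\begin{remark}
If $n=2$ and $\Lambda>3$, or if $n=3$ and $\Lambda>5/2$, then $d>n-1$.
The same holds in every dimension for large $\Lambda$.
Taking $s>n-1$ in Theorem \ref{thm:main} (ii), we get a domain whose complement is uniformly $p$-fat for every $p>1$.
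By \cite{Hara}, every unweighted operator of $p$-Laplace type has a strong barrier comparable to a power of $\delta$ on this domain.
The operator $L$ has no barrier at any point of $E$.
\end{remark}

\section{Applications to Dirichlet problems}\label{sec:Dirichlet}

\begin{theorem}\label{thm:Dirichlet}
Let $\Omega$ be a bounded open set satisfying \eqref{eqn:thick} with $\Gamma=\partial\Omega$ and $d<s\le n$.
Let $0<\alpha<\alpha_0$, $g\in C^\alpha(\partial\Omega)$ and $f\in C(\Omega)$, and assume that $|f|\le M\delta^{\alpha-2}$.
Then \eqref{eqn:problem} has a viscosity solution $u\in C^\alpha(\cl\Omega)$ with
\[
[u]_{C^\alpha(\cl\Omega)}\le C\bigl(M+[g]_{C^\alpha(\partial\Omega)}\bigr),
\qquad C=C(n,\Lambda,s,\gamma,\alpha).
\]
For every $0<s<d$, the statement fails: there are $\Omega$ and $L$ for which the problem with $f=-1$ and $g=0$ has no solution in $C(\cl\Omega)$.
\end{theorem}

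\begin{proof}
A Whitney extension $\tilde g$ of $g$ is smooth in $\Omega$ and satisfies $[\tilde g]_{C^\alpha}\le C[g]_{C^\alpha}$ and $|D^2\tilde g|\le C[g]_{C^\alpha}\delta^{\alpha-2}$.
The operator $F(x,X+D^2\tilde g)-F(x,D^2\tilde g)$ again satisfies \eqref{eqn:elliptic}.
We may therefore assume that $g=0$.

Exhaust $\Omega$ by smooth open sets $\Omega_k\Subset\Omega$.
Let $u_k$ solve the equation in $\Omega_k$ with zero boundary values.
Then $\M(D^2(\pm u_k))\ge-M\delta^{\alpha-2}$.
Comparison with the barrier in \eqref{eqn:barrier} gives
\[
|u_k|\le Mw\le CM\delta^\alpha .
\]
By the interior estimates, a subsequence converges locally uniformly to a solution $u$ with the same bound.
This bound controls the H\"older quotient when $|x-y|\ge\delta(x)/4$.
For the other pairs, use the scaled interior estimate in $B(x,\delta(x)/2)$ and $\alpha<\alpha_{KS}$.

For the last assertion, take $\Omega$ and $L$ from Theorem \ref{thm:main} (ii).
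A solution would be a positive $L$-supersolution vanishing on $E$, contrary to \eqref{eqn:minimum}.
\end{proof}

\begin{theorem}\label{thm:Kellogg}
Let $\Omega$ be any bounded open set.
\begin{enumerate}
\item[(i)]
Let $d<s\le n$, and let $\kappa$ be as in Proposition \ref{prop:growth}.
A point $\xi\in\partial\Omega$ is $\Lambda$-regular if
\begin{equation}\label{eqn:wiener}
\sum_{j=1}^\infty\gamma_j^\kappa=\infty,
\quad\text{where}\quad
\gamma_j:=4^{js}\,\Hc\bigl(\cl B(\xi,4^{-j})\setminus\Omega\bigr).
\end{equation}
\item[(ii)]
The boundary points which are not $\Lambda$-regular form a set of Hausdorff dimension at most $d(n,\Lambda)$.
\item[(iii)]
There are a bounded domain and an operator $L=\tr(AD^2\,\cdot\,)$, with $A$ smooth in the domain and $I\le A\le\Lambda I$, whose irregular points form a set of Hausdorff dimension exactly $d(n,\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
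(i) Let $\mathcal S$ consist of all $v\in C(\cl\Omega)$ which are subsolutions in $\Omega$ and satisfy $v\le|x-\xi|^2$ on $\partial\Omega$.
It contains $|x-\xi|^2$, and its members are bounded above by $(\diam\Omega)^2$.
By Lemma \ref{lem:perron}, $w=\sup_{v\in\mathcal S}v$ has the first two properties in \eqref{eqn:regular}.

For $v\in\mathcal S$ and $k\ge1$, the extension of $(v-16^{-k})_+$ by zero is a subsolution in $B(\xi,4^{-k})$.
Repeated use of Proposition \ref{prop:growth} gives, for $l>k$,
\[
w\le16^{-k}+(\diam\Omega)^2\prod_{j=k+1}^l(1-c\gamma_j^\kappa)
\quad\text{in}\ \Omega\cap B(\xi,4^{-l}).
\]
Let $l\to\infty$ and then $k\to\infty$.

(ii) Fix $d<s\le n$.
By (i), a point which is not $\Lambda$-regular has $\gamma_j\to0$.
It therefore belongs to one of the sets
\[
T_k=\bigl\{\xi\in\partial\Omega:\Hc(\cl B(\xi,r)\setminus\Omega)\le(r/4)^s\ \text{for all}\ 0<r\le1/k\bigr\}.
\]
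Let $T\subset T_k$ be contained in a ball of radius $1/(4k)$.
In computing $\Hc(T)$, we may restrict ourselves to covers by balls $B_i$ which meet $T$ and have radii $r_i\le1/(2k)$.
If $\xi_i\in T\cap B_i$, then $T\cap B_i\subset\cl B(\xi_i,2r_i)\setminus\Omega$.
Hence $\Hc(T\cap B_i)\le2^{-s}r_i^s$.
Summing and taking the infimum over covers, we get $\Hc(T)\le2^{-s}\Hc(T)$, so $\Hc(T)=0$.
Thus $\bigcup_kT_k$ has $s$-dimensional measure zero.
Let $s\downarrow d$.

(iii) Choose $s_k\uparrow d$, and choose disjoint closed balls $\cl{B^k}\subset B_1\setminus\{0\}$ which shrink to the origin.
Transplant the example of Theorem \ref{thm:main} (ii) with $s=s_k$ by a similarity that maps $B_3$ onto $B^k$.
Denote the resulting set by $E_k$ and the resulting coefficients by $A_k$.
Let
\[
\Omega=B_2\setminus\Bigl(\{0\}\cup\bigcup_kE_k\Bigr).
\]
This set is a domain.
A partition of unity gives smooth coefficients $I\le A\le\Lambda I$ on $\Omega$ with $A=A_k$ on $B^k\setminus E_k$.

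Let $u$ be the Perron solution of $Lu=0$ with data $1$ on $\partial B_2$ and $0$ on the rest of the boundary.
The points of $\partial B_2$ are regular, so $u>0$ in $\Omega$ by the strong maximum principle.
By \eqref{eqn:minimum}, $u$ is bounded away from zero on $B^k\setminus E_k$.
Hence every point of $\bigcup_kE_k$ is irregular.
This set has dimension $d$, and (ii) gives the opposite inequality.
\end{proof}

\end{document}
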